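\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{sathm}{Strong approximation theorem}
\newtheorem*{hensel}{Hensel's lemma}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\title{Existence and size of rational spherical designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all $d$ and $t$, the sphere $S^d$ contains a spherical $t$-design whose points have rational coordinates. The logarithm of the smallest possible size has order $t\log t$ for $d=1$ and order $t$ for each fixed $d\ge2$, whereas real designs of size polynomial in $t$ are known. The proofs combine local decodability with strong approximation.
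\end{abstract}
\maketitle

\section{Introduction}

Let $S^d$ be the unit sphere in $\RR^{d+1}$ and let $\sigma$ be its uniform probability measure. A \emph{spherical $t$-design} is a finite nonempty subset $Y$ of $S^d$ such that
\begin{equation}\label{eqn:design}
\frac{1}{\abs{Y}}\sum_{x\in Y}f(x)=\int_{S^d}f\,d\sigma
\end{equation}
for every polynomial $f$ of degree at most $t$. The design is \emph{rational} if $Y\subseteq\QQ^{d+1}$. For instance, the $24$ points obtained from
\[
(\pm1,0,0,0)\quad\text{and}\quad(\pm\tfrac12,\pm\tfrac12,\pm\tfrac12,\pm\tfrac12)
\]
by permuting coordinates form a rational $5$-design in $S^3$. Spherical designs go back to Delsarte, Goethals, and Seidel~\cite{DGS} and play a role in numerical integration, coding theory, and the theory of lattices; see~\cite{BB} for a survey.

Seymour and Zaslavsky~\cite{SZ} showed that spherical $t$-designs exist for all $d$ and~$t$. Their smallest size $N(d,t)$ satisfies
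\begin{equation}\label{eqn:DGS}
N(d,t)\ge\binom{d+\lfloor t/2\rfloor}{d}
\end{equation}
by~\cite{DGS}, and Bondarenko, Radchenko, and Viazovska~\cite{BRV} proved that $N(d,t)$ has order $t^d$ for fixed $d$. These existence proofs are topological and give no control over the arithmetic of the points. Cui, Xia, and Xiang~\cite{CXX} obtained rational designs on intervals, and spherical designs in which every coordinate except the first is rational. Xiang~\cite{Xiang} later gave explicit spherical designs, again with irrational coordinates. The existence of rational spherical $t$-designs for all $d$ and $t$ was left unresolved by these works and, to our knowledge, has remained open, even for the circle.

Write $N_\QQ(d,t)$ for the smallest size of a rational $t$-design in $S^d$. Our first result settles the existence problem.

\begin{thm}\label{thm:existence}
Rational spherical $t$-designs in $S^d$ exist for all integers $d,t\ge1$, and
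\[
N_\QQ(d,t)\le(d+t)^{ct}
\]
for a universal constant $c$.
\end{thm}

By~\eqref{eqn:DGS}, only the value of $c$ can be improved when $d\ge t^2$ and $t\ge2$. Our second result concerns fixed $d$, where rational designs turn out to be far larger than real ones.

\begin{thm}\label{thm:size}
There is a universal constant $c$ with the following properties.
\begin{enumerate}[(i)]
\item $N_\QQ(1,t)\ge(t/c)^t$ for all $t\ge1$.
\item $N_\QQ(d,t)\ge3^{\lfloor t/4\rfloor}/(d+t)^2$ for all $d,t\ge1$.
\item $N_\QQ(d,t)\le c^t$ whenever $d\ge2$ and $t$ is sufficiently large in terms of $d$.
\end{enumerate}
\end{thm}

Thus $\log N_\QQ(d,t)$ has order $t\log t$ for $d=1$ and order $t$ for every fixed $d\ge2$. We do not determine the leading constants.

Our starting point is the approach of Kuperberg, Lovett, and Peled~\cite{KLP}, in the form in which Schmidt and Wei\ss~\cite{SW} applied it to ordered orthogonal arrays. There, M\"obius inversion provides short integer combinations of points that isolate a single basis function, and these \emph{local decoders} control both the integer relations and the divisibility conditions. We transport such decoders from a grid to the sphere. The main theorem of~\cite{KLP} itself is not available, since it requires a transitive symmetry group on a finite set that already has the correct averages. We replace it by a rounding argument. For Theorem~\ref{thm:size}~(iii) the explicit decoders are too long, and we use shorter ones found by the pigeonhole principle.

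Section~\ref{sec:framework} sets up the framework and quotes the results that we need. Theorems~\ref{thm:existence} and~\ref{thm:size} are proved in Sections~\ref{sec:existence} and~\ref{sec:size}. Throughout, $c$ denotes a positive universal constant, whose value may change from one occurrence to the next.

\section{The framework}\label{sec:framework}

Put $n=d+1$ and let $\ee_1,\dots,\ee_n$ be the standard basis of $\QQ^n$. For a ring $R$, let $S^d(R)$ be the set of solutions of $x_1^2+\dots+x_n^2=1$ in $R^n$. The \emph{denominator} of $x\in\QQ^n$ is the least positive integer $q$ with $qx\in\ZZ^n$. We write $v_\ell$ for the $\ell$-adic valuation.

Let $V$ be the space of functions on $S^d$ given by rational polynomials of degree at most $t$. The monomials $x^\alpha$ with $\abs{\alpha}\le t$ and $\alpha_n\le1$ form a basis of $V$, and every integer polynomial of degree at most $t$ agrees on $S^d$ with an integer combination of them. The dimension $D$ of $V$ is at most $\min\{(n+1)^t,(t+1)^n\}$. Let $\phi(x)$ be the vector of values of the basis monomials at~$x$. We identify a vector $v$ of length $D$, over any field containing $\QQ$, with the linear functional $f\mapsto v(f)$ that takes these values on the basis. The coordinate $v(1)$ is the \emph{mass} of~$v$. Integration is such a functional and is again denoted by $\sigma$. For real $v$ put
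\[
\norm{v}=\sup\{\abs{v(f)}:f\in V\otimes\RR,\ \norm{f}_\infty\le1\},
\]
so that $\norm{\phi(x)}=\norm{\sigma}=1$ for $x\in S^d$.

A nonempty multiset $Y$ of points in $S^d(\QQ)$ satisfies~\eqref{eqn:design} precisely when
\[
\sum_{x\in Y}\phi(x)=\abs{Y}\,\sigma.
\]
We then call $Y$ a \emph{multidesign}. Repeated points will be removed in Lemma~\ref{lem:distinct}.

\subsection*{Conditions}
\begin{enumerate}[label=(C\arabic*),font=\bfseries,leftmargin=3em]
\item \textbf{Divisibility.} There is a positive integer $c_1$ with $c_1\sigma\in\ZZ^D$.
\item \textbf{Positivity.} There is a finite set $X_0\subseteq S^d(\QQ)$ such that the convex hull of $\phi(X_0)$ contains $\sigma+u$ for every real $u$ of mass $0$ with $\norm{u}\le1/(6D)$.
\item \textbf{Local decodability.} There are a finite set $X_1\subseteq S^d(\QQ)$ and positive integers $m$ and $c_2$ such that every $v\in\ZZ^D$ admits a function $\gamma\colon X_1\to\ZZ$ with
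\[
\sum_{x\in X_1}\gamma(x)\phi(x)=mv\quad\text{and}\quad\max_{x\in X_1}\abs{\gamma(x)}\le c_2\norm{v}.
\]
\end{enumerate}

\begin{lem}\label{lem:rounding}
Suppose that (C1)--(C3) hold and that the points of $X_0\cup X_1$ have denominators at most $q$. Then there is a multidesign of size $N$ for every multiple $N$ of $c_1m$ with
\[
N\ge24D\abs{X_1}q^t\bigl(m+c_2(D+\abs{X_1})\bigr).
\]
\end{lem}
\begin{proof}
Let $\rho$ be the average of $\phi$ over $X_1$ and put $\eta=1/(12D)$. By (C2) and Carath\'eodory's theorem, $\sigma+\eta(\sigma-\rho)$ is a convex combination of at most $D$ vectors in $\phi(X_0)$. Hence $\sigma=\sum_{x\in X}\lambda_x\phi(x)$, where $X_1\subseteq X$, $\abs{X}\le D+\abs{X_1}$, all $\lambda_x$ are nonnegative, and $\lambda_x\ge1/(24D\abs{X_1})$ on $X_1$.

Let $q_x$ be the denominator of $x$ and let $a_x$ be the largest multiple of $mq_x^t$ not exceeding $N\lambda_x$. Then $N\sigma-\sum_xa_x\phi(x)=mv$ with $v\in\ZZ^D$ and $\norm{v}\le\abs{X}q^t$. Take $\gamma$ from (C3) and extend it by zero to $X$. The integers $a_x+\gamma(x)$ are nonnegative by the assumption on $N$, and $\sum_x(a_x+\gamma(x))\phi(x)=N\sigma$. Comparing masses shows that they sum to $N$.
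\end{proof}

The next two results are needed only for Theorem~\ref{thm:size}~(iii). The first is a special case of Sardari's theorem, which has the exponent $4+\varepsilon$ for $n\ge5$ and $6+\varepsilon$ for $n=4$ in place of $7$.

\begin{sathm}[\cite{Sardari}]
For each $n\ge4$ there is a constant $C_n$ as follows. Let $k$ be a positive integer, let $0<r<1$, let $x\in S^{n-1}$, and let $H$ be an odd integer with $H\ge C_n(k/r)^7$. For every prime $\ell$, let $\xi_\ell\in\ZZ_\ell^n$ satisfy $\xi_\ell\cdot\xi_\ell=H$. Then there is $\xi\in\ZZ^n$ with $\xi\cdot\xi=H$ such that $\abs{\xi/\sqrt H-x}\le r$ and $\xi-\xi_\ell\in k\ZZ_\ell^n$ for all $\ell$.
\end{sathm}

\begin{hensel}
Let $G\colon\ZZ_\ell^k\to\ZZ_\ell^k$ be given by convergent power series over $\ZZ_\ell$, and let $J$ be its Jacobian matrix at $0$. If $J$ is invertible and $\ell^eJ^{-1}$ has entries in $\ZZ_\ell$, then the image of $G$ contains $G(0)+\ell^{2e+1}\ZZ_\ell^k$.
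\end{hensel}

\section{Proof of Theorem~\ref{thm:existence}}\label{sec:existence}

We verify the three conditions and then pass from multisets to sets. We use the stereographic parametrisation
\[
x(y)=\frac{(2y,\,1-\abs{y}^2)}{w(y)},\quad\text{where $w(y)=1+\abs{y}^2$ and $y\in\RR^d$},
\]
and the infinitesimal rotations $L_{ab}=x_a\partial_b-x_b\partial_a$ for $a<b$. The latter act on $V$ by integer matrices.

\subsection*{(C1) Divisibility}
The spherical Laplacian $\Delta=\sum_{a<b}L_{ab}^2$ is diagonalisable on $V$ with eigenvalues $-k(k+d-1)$ for $0\le k\le t$, and its kernel consists of the constants. With $c_1=\prod_{k=1}^tk(k+d-1)$ we therefore have
\begin{equation}\label{eqn:casimir}
c_1\sigma(f)=\prod_{k=1}^t\bigl(\Delta+k(k+d-1)\bigr)f\quad\text{for $f\in V$}.
\end{equation}
This gives (C1). We record that $c_1\le(d+t)^{2t}$ and $v_2(c_1)\le2t+d$.

\subsection*{(C2) Positivity}
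Put $R=8n^3t$ and
\[
X_0=\{\pm x(y):y\in R^{-1}\ZZ^d,\ \abs{y}\le1\}.
\]
Then $\abs{X_0}\le2(2R+1)^d$, and the denominators are at most $2R^2$. The following argument is of Marcinkiewicz--Zygmund type; compare~\cite{MNW}.

\begin{lem}\label{lem:positivity}
The set $X_0$ satisfies (C2).
\end{lem}
\begin{proof}
The map $y\mapsto x(y)$ stretches lengths by a factor of at most $2$. So every $x\in S^d$ is within geodesic distance $\varepsilon=1/(4n^2t)$ of some $\tilde x\in X_0$, and $\tilde x=\exp(A)x$ for a skew-symmetric matrix $A$ with entries at most $\varepsilon$ in absolute value. For $g\in V\otimes\RR$, Taylor expansion gives
\[
\abs{g(\tilde x)-g(x)}\le E(x):=\sum_{k\ge1}\frac{\varepsilon^k}{k!}\sum_W\abs{(Wg)(x)},
\]
where $W$ runs over the words of length $k$ in the $L_{ab}$. Bernstein's inequality in $L^1$~\cite[Chapter~X]{Zygmund}, applied on the orbits of the rotations in the $(a,b)$-plane, gives $\norm{L_{ab}g}_1\le t\norm{g}_1$, with norms taken with respect to $\sigma$. Hence $\norm{E}_1\le(\exp(1/4)-1)\norm{g}_1\le\norm{g}_1/3$.

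Suppose that $g\ne0$ and $\sigma(g)=0$. The positive part of $g$ has integral $\norm{g}_1/2$, so integration shows that $\max_{X_0}g\ge\norm{g}_1/6$. The reproducing kernel of $V$ equals $D$ on the diagonal, and so $\norm{g}_\infty\le D\norm{g}_1$. For $u$ as in (C2) we obtain $u(g)\le\max_{X_0}g$. Adding constants to $g$ shows that $(\sigma+u)(f)\le\max_{X_0}f$ for all $f\in V\otimes\RR$. Thus no hyperplane separates $\sigma+u$ from $\phi(X_0)$.
\end{proof}

\subsection*{(C3) Local decodability}
Let $X_1$ be the set of points $x(\eta)$, where $\eta$ is a vector of $d$ nonnegative integers with sum at most $2t$. Then $\abs{X_1}\le(d+1)^{2t}$, and the denominators are at most $1+4t^2$.

\begin{lem}\label{lem:decoding}
The set $X_1$ satisfies (C3) with $m=2^t(2t)!$ and $c_2\le(d+t)^{ct}$.
\end{lem}
\begin{proof}
We regard elements of $V$ as functions of $y$. For $\abs{\alpha}\le j\le t$ we have
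\begin{equation}\label{eqn:chart}
y^\alpha w^{-j}=2^{-j}x_1^{\alpha_1}\cdots x_d^{\alpha_d}(1+x_n)^{j-\abs{\alpha}}.
\end{equation}
These functions span $V$ and are bounded by $1$. In view of the identity
\begin{equation}\label{eqn:reduce}
y_1^2=w-1-y_2^2-\dots-y_d^2,
\end{equation}
those with $\alpha_1\le1$ already span $V$.

The products $y^\alpha w^k$ with $\alpha_1\le1$ and $k\ge0$ form a basis of $\QQ[y]$. Given $v\in\ZZ^D$, define a linear functional $\tilde v$ on $\QQ[y]$ by
\[
\tilde v(y^\alpha w^k)=\begin{cases}v(y^\alpha w^{k-t})&\text{if $\abs{\alpha}+k\le t$},\\0&\text{otherwise}.\end{cases}
\]
Then $\tilde v(w^tf)=v(f)$ for all $f\in V$. By~\eqref{eqn:chart} and~\eqref{eqn:reduce}, the value of $\tilde v$ on a monomial of degree at most $2t$ lies in $2^{-t}\ZZ$ and has absolute value at most $(d+1)^t\norm{v}$.

Write $\binom y\beta=\prod_i\binom{y_i}{\beta_i}$. M\"obius inversion on the grid gives Newton's formula
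\begin{equation}\label{eqn:newton}
p(y)=\sum_{\abs{\beta}\le\deg p}\binom y\beta\sum_{0\le\eta\le\beta}(-1)^{\abs{\beta-\eta}}\binom\beta\eta p(\eta)
\end{equation}
for every polynomial $p$. Here the absolute value of a multi-index is the sum of its entries. Applying $\tilde v$ with $p=w^tf$, which has degree at most $2t$, we find that $mv=\sum_\eta\gamma(x(\eta))\phi(x(\eta))$, where
\[
\gamma(x(\eta))=w(\eta)^t\sum_{\beta\ge\eta,\ \abs{\beta}\le2t}(-1)^{\abs{\beta-\eta}}\binom\beta\eta\,m\,\tilde v\biggl(\binom y\beta\biggr).
\]
The coefficients of $\binom y\beta$ lie in $\frac1{(2t)!}\ZZ$, and their absolute values sum to $1$. Therefore $\gamma$ is integer-valued and bounded by $(1+4t^2)^t4^t(d+1)^{3t}m\norm{v}$.
\end{proof}

\subsection*{Repeated points}
Let $\TT=\{z\in\QQ(i):\abs{z}=1\}$. For a multiset $B$ in $\TT$, put
\[
\mu(B)=\biggl(\sum_{z\in B}z^j\biggr)_{1\le j\le t}.
\]

\begin{lem}\label{lem:distinct}
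If there is a multidesign of size $N$, then $N_\QQ(d,t)\le cNt^2\log^2(2tN)$.
\end{lem}
\begin{proof}
Let $p_1,\dots,p_J$ be the distinct points of the multidesign and $a_1,\dots,a_J$ their multiplicities. After a rational reflection we may assume that no $p_j$ has first coordinate $0$. Let $z\in\TT$ act on $S^d(\QQ)$ by multiplying $x_1+ix_2$ by~$z$. Each $p_j$ has trivial stabiliser, so at most $N^2$ elements of $\TT$ map some $p_j$ to a different $p_{j'}$. Call these elements bad.

Put $r=\lceil c\log(2tN)\rceil$ with $c$ large, and $s=t^2r^2$. Let $q$ be the product of the first $r$ primes congruent to $1$ modulo $4$, so that $\log q\le c'r\log r$ for a universal constant $c'$. Factoring these primes as $\pi\bar\pi$ and taking subproducts of the $r$ numbers $\bar\pi/\pi$ gives $2^r$ elements of $\TT\cap q^{-1}\ZZ[i]$. We can greedily select a subset $Z$ of them in which no quotient is bad and
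\[
\abs{Z}\ge2^r/(N^2+1)\ge2s^2N.
\]
The number of $s$-subsets of $Z$ is at least $(2sN)^s\ge2^ss!N^s$, and $\mu$ takes at most $(3sq^t)^{2t}<2^s$ values on them. So more than $s!N^s$ of them share the same value. By the sunflower lemma~\cite{ER}, there are $N$ among these whose pairwise intersections coincide. Deleting the common intersection leaves disjoint nonempty sets $C_1,\dots,C_N$ of equal size at most $s$ and with equal $\mu$.

The points $zp_j$ with $1\le j\le J$ and $z\in C_1\cup\dots\cup C_{a_j}$ are distinct. They form a set $Y$ of size $N\abs{C_1}$. For $f\in V$, the value $f(zx)$ is a Laurent polynomial in $z$ with exponents between $-t$ and $t$. Hence $F(x)=\sum_{z\in C_k}f(zx)$ does not depend on $k$. Since $F\in V$, we get
\[
\sum_{x\in Y}f(x)=\sum_ja_jF(p_j)=N\sigma(F)=N\abs{C_1}\sigma(f).\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:existence}}
Conditions (C1)--(C3) hold with each of $c_1$, $c_2$, $m$, $D$, $\abs{X_1}$, and $q^t$ bounded by $(d+t)^{ct}$. Lemma~\ref{lem:rounding} gives a multidesign whose size obeys a bound of the same form, and Lemma~\ref{lem:distinct} turns it into a rational design.\hfill\qed

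\section{Proof of Theorem~\ref{thm:size}}\label{sec:size}

We begin with the lower bounds. They are $\ell$-adic obstructions of the kind found by Arkhipov and Karatsuba~\cite{AK} and, for the Hilbert--Kamke problem, by Arkhipov~\cite{Arkhipov}. Let $Y$ be a rational $t$-design of size $N$.

\subsection*{Proof of (i)}
Identify $S^1(\QQ)$ with $\TT$. Let $\ell<t$ be a prime congruent to $3$ modulo $4$ and put $k=\lfloor t/(\ell+1)\rfloor$. Since $\ell$ is inert in $\ZZ[i]$, every $z\in\TT$ is an $\ell$-adic unit with $z^{\ell+1}\equiv z\bar z=1\pmod\ell$. Hence $\abs{1-z^{\ell+1}}^{2k}$ has valuation at least $2k$. This function belongs to $V$ and has integral $\binom{2k}k$, whose $\ell$-part is at most $2k\le t$. So~\eqref{eqn:design} gives $v_\ell(N)\log\ell\ge2k\log\ell-\log t$. Summing over $\ell$, and using Chebyshev's bound and Mertens' estimate $\sum_\ell(\log\ell)/\ell=\frac12\log t+O(1)$ for this residue class, we obtain $\log N\ge t\log t-ct$.\hfill\qed

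\subsection*{Proof of (ii)}
We may assume that $k=\lfloor t/4\rfloor$ is positive. With $A(b,j)=b(b+2)\cdots(b+2j-2)$, the beta integral gives
\[
I(j,h):=\int x_1^{2j}(1-x_1^2)^h\,d\sigma=\frac{A(1,j)A(d,h)}{A(d+1,j+h)}.
\]
Counting multiples of powers of $3$ shows that $0\le v_3(A(b,j))-v_3(j!)\le\log_3(b+2j-2)$ for $b,j\ge1$. Consequently
\[
v_3(I(k,k))\le2\log_3(d+t)\quad\text{and}\quad v_3(I(j,0))\ge-\log_3(d+t)\quad\text{for $2j\le t$}.
\]
Let $a\ge0$ be minimal such that $3^ax_1$ is $3$-integral for all $x\in Y$.

If $a=0$, then $x_1^{2k}(1-x_1^2)^k$ is divisible by $3^k$ on $Y$. Hence $v_3(N\,I(k,k))\ge k$, and the bound follows.

If $a\ge1$, then $u=9^ax_1^2$ is congruent to $0$ or $1$ modulo $3$ on $Y$, and the number $N_1$ of points with $u\equiv1$ is positive. The integer polynomial
\[
g(u)=\sum_{j=k}^{2k-1}\binom{2k-1}ju^j(1-u)^{2k-1-j}
\]
is divisible by $u^k$, and $1-g(u)$ is divisible by $(1-u)^k$. Thus $\sum_Yg(u)\equiv N_1\pmod{3^k}$. By~\eqref{eqn:design}, this sum is an integer combination of the numbers $9^{aj}I(j,0)$ with $k\le j<2k$. Therefore $v_3(N_1)\ge k-\log_3(d+t)$, and $N\ge N_1\ge3^k/(d+t)$.\hfill\qed

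\medskip
It remains to prove (iii). From now on $d\ge3$ is fixed and $t$ is sufficiently large in terms of $d$. The case $d=2$ is deduced at the end. Constants implied by $O(\cdot)$ may depend on $d$, while $c$ remains universal. A positive number is \emph{moderate} if it is at most $\exp(t^{O(1)})$. We first construct multisets that can absorb a small error whose denominator is a power of $5$. We then solve the design equations over $\RR$ and over the fields $\QQ_\ell$, and approximate these solutions so well that only such an error remains.

\subsection*{Decoders on the circle}
For $\pi=2\pm i$, put $z_\pi=\bar\pi/\pi$. This element of $\TT$ has valuation $-1$ at $\pi$ and is integral at all other primes of $\ZZ[i]$. The completion of $\ZZ[i]$ at $\pi$ is $\ZZ_5$.

\begin{lem}\label{lem:clearing}
There is a universal integer $c$ such that, for every integer $L\ge t^2$ and every $v\in5^{-L}13^{-t^2}\ZZ[i]^t$, some multiset $B$ of exactly $2^{ct}L$ elements of $\TT\cap5^{-2L}13^{-t}\ZZ[i]$ satisfies $v+\mu(B)\in13^{-t^2}\ZZ[i]^t$.
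\end{lem}
\begin{proof}
Fix $\pi$ and put $u=(5+12i)/13$. This is a $\pi$-adic unit and not a root of unity, so $v_\pi(u^k-1)\le c+v_5(k)$ for $k\ge1$. By Lagrange interpolation at the nodes $u,\dots,u^t$, there is an integer $e\le ct$ such that $5^e$ times the inverse of the Vandermonde matrix $(u^{jh})_{1\le j\le t,\,0\le h<t}$ is $\pi$-integral.

Say that $v$ has level $k$ if $v_\pi(v_j)\ge e-jk$ for all $j$. In this case there are $a_h\in\ZZ_5$ with $v_j=z_\pi^{jk}\sum_ha_hu^{jh}$ for all $j$. Choose integers $b_h\equiv-a_h\pmod{5^{e+t}}$ with $0\le b_h<5^{e+t}$, and take $b_h$ copies of $z_\pi^ku^h$. Adding their moments to $v$ gives a vector whose $j$-th entry has valuation at least $e+t-jk$. So the new vector has level $k-1$.

Initially $v$ has level $2L$, and after $2L$ steps it is $\pi$-integral. The points used are integral at $\bar\pi$, so the two choices of $\pi$ can be treated one after the other. No power of $13$ beyond $13^{t^2}$ occurs in the denominators. We have used at most $4Lt5^{e+t}$ points, and we fill up with copies of $1$.
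\end{proof}

The first step of the next proof resembles Hua's counting argument for Tarry's problem~\cite{Hua}. The point of the lemma is that neither $\kappa$ nor the bound on the denominator of $b$ depends on $L$.

\begin{lem}\label{lem:switch}
There is a nonzero rational number $\kappa$, with numerator and denominator of moderate absolute value, that has the following property. For every integer $L\ge2t^4$, there are $K\le2^{ct}L$ and $b\in13^{-t^2}\ZZ[i]^t$ such that, for every $s\in5^{-L}\ZZ$ with $\abs{s}\le1$, some multiset $B(s)$ of $K$ elements of $\TT\cap\ZZ[i,\frac1{65}]$ satisfies
\[
\mu(B(s))=b+(\kappa s,0,\dots,0).
\]
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:clearing}, with $t^4$ in place of $L$, to the vectors $v=(a5^{-t^4},0,\dots,0)$ for integers $0\le a<5^{t^4}$. The resulting vectors $v+\mu(B)$ lie in $13^{-t^2}\ZZ[i]^t$ and have entries bounded by $2^{ct}t^4+1$. So they take at most $\exp(ct^3)$ values, and two of them coincide. This gives multisets $A$ and $A'$ of equal size at most $2^{ct}$ with
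\[
\mu(A)-\mu(A')=(\kappa,0,\dots,0),\qquad\kappa\in5^{-t^4}\ZZ,\quad0<\abs{\kappa}<1.
\]

Let $Z$ consist of four copies of each $z_\pi^k$, for $\pi=2\pm i$ and $1\le k\le L$, and of $9L$ copies of each of $\pm1,\pm i$. Subtracting at most four copies of $z_\pi^k$ from $s$, successively for $k=L,\dots,1$ and for both $\pi$, we arrive at a Gaussian integer of absolute value at most $1+8L$. Hence $s$ is the sum of a submultiset $Z'$ of $Z$.

Form the union of the multisets $zA$ for $z\in Z'$ and $zA'$ for $z\in Z\setminus Z'$. Its size is $44L\abs{A}$, and its moment vector is $v+(\kappa s,0,\dots,0)$, where
\[
v=\sum_{z\in Z}\mu(zA')\in5^{-2tL}13^{-t^2}\ZZ[i]^t
\]
does not depend on $s$. We obtain $B(s)$ by adjoining the multiset that Lemma~\ref{lem:clearing}, with $2tL$ in place of $L$, provides for $v$.
\end{proof}

\subsection*{Decoders on the sphere}
For a skew-symmetric matrix $A$ and a number $a$, put $h=(I-A)(I+A)^{-1}$ and
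\[
\omega(z)=h\Bigl(\frac{2a\operatorname{Re}z}{1+a^2},\frac{2a\operatorname{Im}z}{1+a^2},\frac{1-a^2}{1+a^2},0,\dots,0\Bigr)\quad\text{for $\abs{z}=1$}.
\]
Then $h\in\mathrm{SO}(n)$, and $\omega$ parametrises a circle in $S^d$. Write $\phi(\omega(z))=\sum_{\abs{j}\le t}\nu_jz^j$ and put $\delta=\nu_1+\nu_{-1}$. Let $\tau$ be the functional that differentiates at $h\ee_1$ in the direction $h\ee_2$. Both $\delta$ and $\tau$ have mass $0$.

\begin{lem}\label{lem:span}
Let $a$ and the entries of $A$ range over the even integers in a suitable interval $[-O(t),O(t)]$. Then the vectors $\delta$ span the space of vectors of mass $0$ in $\QQ^D$, and so do the vectors $\tau$.
\end{lem}
\begin{proof}
For $f\in V$, multiplication by $((1+a^2)\det(I+A))^t$ turns $\delta(f)$ and $\tau(f)$ into polynomials of degree $O(t)$ in the parameters. If either vanishes on the stated grid, then it vanishes identically. The matrices $h$ are dense in $\mathrm{SO}(n)$, and as $a\to0$ the quotient $\delta(f)/(2a)$ tends to the derivative of $f$ at $h\ee_3$ in the direction $h\ee_1$. In both cases it follows that $f$ is constant.
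\end{proof}

Choose from this lemma circles $\omega_1,\dots,\omega_{D-1}$ whose vectors $\delta_k$ form a basis, and matrices $h_1,\dots,h_{D-1}$ whose vectors $\tau_k$ form a basis. Note that $\omega_k$ maps elements of $\TT\cap\ZZ[i,\frac1{65}]$ to points with odd denominator. All the entries involved have numerators and denominators bounded by $t^{O(t)}$. By Cramer's rule there is a moderate even integer $M$ with the following properties.
\begin{enumerate}[label=(M\arabic*),leftmargin=3em]
\item The vector $M\sigma$, the matrices $Mh_k$, and the vectors $13^{-t^2}M\nu_j$ of the chosen circles have entries in $\ZZ[i]$.
\item Every vector of mass $0$ in $M\ZZ^D$ is an integer combination of the $\tau_k$.
\item For every $L\ge0$, every vector of mass $0$ in $5^{-L}M\ZZ^D$ with entries at most $1/M$ in absolute value equals $\sum_k\kappa s_k\delta_k$, where $s_k\in5^{-L}\ZZ$ and $\abs{s_k}\le1$.
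\end{enumerate}

\subsection*{Solutions at odd primes}
We need a crude form of the local solubility of the Hilbert--Kamke system; compare~\cite{Arkhipov}.

\begin{lem}\label{lem:HK}
There is $K_0\le2^{ct}$ such that every prime $\ell$ has a power $Q\le2^{ct}\ell$ for which each vector in $Q\ZZ_\ell^{2t}$ equals $(s_1^j+\dots+s_{K_0}^j)_{1\le j\le2t}$ for some $s_1,\dots,s_{K_0}\in\ZZ_\ell$.
\end{lem}
\begin{proof}
Put $T=2t$. Unused variables are set to $0$. If $\ell>T^2$, then by the Chevalley--Warning theorem the first $T$ power sums in $T^2$ variables have a nontrivial common zero modulo $\ell$. The multiplicities of its nonzero entries are not divisible by $\ell$, so by Vandermonde's determinant it has more than $T$ distinct entries. Varying $T$ of these and applying Hensel's lemma with $e=0$ gives the claim with $Q=\ell$.

If $\ell\le T^2$, let $\ell^e$ be the $\ell$-part of $(T-1)!\operatorname{lcm}(1,\dots,T)$. Then $\ell^e\le2^TT$, and $\ell^e$ times the inverse of $(jk^{j-1})_{1\le j,k\le T}$ is $\ell$-integral by Lagrange interpolation. Take $Q=\ell^{2e+1}$ copies of each of $1,\dots,T$. All power sums are divisible by~$Q$, and Hensel's lemma applies when one copy of each number is varied.
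\end{proof}

\begin{lem}\label{lem:odd}
Every odd prime $\ell$ dividing $M$ has a power $q_\ell$ such that $\prod_\ell q_\ell$ is moderate and the following holds. If the mass of $v\in M^{-1}\ZZ^D$ is an integer $N'\ge DK_0$, then $v$ is a sum of $N'$ vectors $\phi(x)$ with $x\in S^d(\QQ_\ell)$ and $q_\ell x\in\ZZ_\ell^n$.
\end{lem}
\begin{proof}
Choose $a,b\in\ZZ_\ell$ with $a^2+b^2=-1$. The parabola
\[
\psi(s)=(1-s^2/2,\ s,\ as^2/2,\ bs^2/2,\ 0,\dots,0)
\]
lies in $S^d(\QQ_\ell)$. The vector $\phi(h_k\psi(s))$ is a polynomial in $s$ of degree at most $2t$ with constant term $\phi(h_k\ee_1)$ and linear coefficient $\tau_k$. By (M1) and (M2),
\[
v-K_0\sum_k\phi(h_k\ee_1)-\bigl(N'-(D-1)K_0\bigr)\phi(\ee_1)=\sum_kb_k\tau_k
\]
with $b_k\in M^{-t-1}\ZZ$. Let $M_\ell$ be the $\ell$-part of $M$ and put $\rho=QM_\ell^{t+1}$. For each~$k$, Lemma~\ref{lem:HK} gives $K_0$ numbers $s\in\ZZ_\ell$ with power sums $(\rho b_k,0,\dots,0)$. The corresponding vectors $\phi(h_k\psi(s/\rho))$ sum to $K_0\phi(h_k\ee_1)+b_k\tau_k$. This represents $v$ as required, with $q_\ell=\rho^2M_\ell$. The product of the $q_\ell$ is moderate because $M$ has only $t^{O(1)}$ prime factors.
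\end{proof}

\subsection*{Solutions at the prime 2}

\begin{lem}\label{lem:two}
Put $e=10t+2d+7$. If the mass of $v\in2^e\ZZ_2^D$ is an integer $N'\ge2^eD$, then $v$ is a sum of $N'$ vectors $\phi(x)$ with $x\in S^d(\ZZ_2)$.
\end{lem}
\begin{proof}
Suppose that $g\in V\otimes\QQ_2$ maps $S^d(\ZZ_2)$ into $\ZZ_2$. Write $g=g_0+x_ng_1$ with $g_0$ and $g_1$ polynomials in $x_1,\dots,x_d$. For $y\in\ZZ_2^d$, the number $1-16\,y\cdot y$ has two square roots, both units. Hence $2g_0(4y)$ and $2g_1(4y)$ lie in $\ZZ_2$. By~\eqref{eqn:newton}, the coefficients of $g$ lie in $2^{-3t-1}\ZZ_2$.

Let $W$ be the $\ZZ_2$-module generated by the functionals $f\mapsto4(L_{ab}f)(x)$ with $x\in S^d(\ZZ_2)$. If they all take values in $\ZZ_2$ at some $f\in V\otimes\QQ_2$, then $2^{3t+3}L_{ab}f$ has integral coefficients for all $a<b$, and so has $2^{3t+3}\Delta f$. By~\eqref{eqn:casimir}, the same holds for $2^{3t+3}c_1(f-\sigma(f))$. By duality, $W$ contains all vectors of mass $0$ in $2^{e_0}\ZZ_2^D$, where $e_0=5t+d+3$.

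Since $\ZZ_2$ is a local ring, some $D-1$ of the generators form a basis of $W$. Let $p_1,\dots,p_{D-1}$ be the corresponding points. The $k$-th of these generators is the derivative at $s=0$ of $\phi(R_k(s)p_k)$, where $R_k(s)$ is the rotation in the relevant coordinate plane with cosine $(1-4s^2)/(1+4s^2)$ and sine $4s/(1+4s^2)$.

Take $2^e$ copies of each $p_k$ and $N'-(D-1)2^e$ copies of $\ee_1$. As $2^e$ divides $N'$, the sum of $\phi$ over these points differs from $v$ by a vector of mass $0$ in $2^e\ZZ_2^D$. Since $e=2e_0+1$, Hensel's lemma removes this difference when one copy of each $p_k$ is replaced by a suitable $R_k(s_k)p_k$.
\end{proof}

\subsection*{Real solutions}
The following fixed point argument is in the spirit of~\cite{SZ} and~\cite{Kane}.

\begin{lem}\label{lem:real}
If the mass of $v\in\RR^D$ is an integer $N'$ with
\[
\norm{v-N'\sigma}+4\abs{X_0}\le N'/(6D),
\]
then $v$ is a sum of $N'$ vectors $\phi(x)$ with $x\in S^d$.
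\end{lem}
\begin{proof}
Let $U$ be the ball of vectors $u$ occurring in (C2). Triangulating the convex hull of $\phi(X_0)$ gives continuous functions $\lambda_x\ge0$ on $U$ with $\sum_{x\in X_0}\lambda_x(u)\phi(x)=\sigma+u$. For each $x\in X_0$, choose a path $\psi_x\colon[0,1]\to S^d$ from $\ee_1$ to $x$.

Given $u\in U$, put $a_x=(N'-\abs{X_0})\lambda_x(u)$. For each $x$, take $\lfloor a_x\rfloor$ copies of $x$ and the point $\psi_x(a_x-\lfloor a_x\rfloor)$. Complete these to $N'$ points with fewer than $\abs{X_0}$ copies of $\ee_1$. The sum $F(u)$ of $\phi$ over these points is continuous in $u$, and $\norm{F(u)-N'(\sigma+u)}\le4\abs{X_0}$. Hence $u\mapsto u+(v-F(u))/N'$ maps $U$ into itself. Brouwer's theorem gives $u$ with $F(u)=v$.
\end{proof}

\subsection*{Proof of (iii)}
Let $L\ge2t^4$ be an integer of size $t^{O(1)}$, to be specified below, and take $K$ and $B(s)$ from Lemma~\ref{lem:switch}. Since $\kappa s$ is real, we have
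\begin{equation}\label{eqn:absorb}
\sum_{k=1}^{D-1}\sum_{z\in B(s_k)}\phi(\omega_k(z))=\beta+\sum_{k=1}^{D-1}\kappa s_k\delta_k,
\end{equation}
where $\beta$ does not depend on the $s_k$. The vector $\beta$ is $2$-integral, and by (M1) it lies in $M^{-1}\ZZ^D$ whatever the value of $L$.

With $e$ as in Lemma~\ref{lem:two}, let $Y_0$ consist of $2^e$ copies of each $\omega_k(B(0))$. Then $\abs{Y_0}\le2^{ct}$ for large $t$. Put
\[
N=2^{c_0t},\qquad N'=N-\abs{Y_0},\qquad v=N\sigma-2^e\beta,
\]
where $c_0$ is a sufficiently large universal integer. Then $v$ has mass $N'$, lies in $M^{-1}\ZZ^D$ and in $2^e\ZZ_2^D$, and satisfies $\norm{v-N'\sigma}\le2\abs{Y_0}$. Since $D$ and $\abs{X_0}$ are $t^{O(1)}$, Lemmas~\ref{lem:odd}, \ref{lem:two}, and~\ref{lem:real} give representations
\[
v=\sum_{j=1}^{N'}\phi(p_{j,\ell})
\]
over $\QQ_\ell$ for every prime $\ell\ne5$ dividing $M$, and over $\RR$, which we index by $\ell=\infty$.

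Let $q_0$ be the product of the $q_\ell$ over the odd primes $\ell\ne5$ dividing $M$, and let $M'$ be the part of $M$ coprime to $5$. Put $r=1/(tMN)$ and $q=5^{L_1}q_0$, where $L_1$ is the least nonnegative integer with $q^2\ge C_n(M'q_0^t/r)^7$. Then $L_1=t^{O(1)}$, and $L_1$ does not depend on $L$. We may therefore fix $L\ge tL_1+2\log_5M$.

For each $j$, apply the strong approximation theorem with $H=q^2$, modulus $M'q_0^t$, and real point $p_{j,\infty}$. We take $\xi_\ell=qp_{j,\ell}$ if $\ell$ divides $M'$, and $\xi_\ell=q\ee_1$ otherwise. Dividing the resulting vector by $q$ gives $p_j\in S^d(\QQ)\cap q^{-1}\ZZ^n$ with
\[
\abs{p_j-p_{j,\infty}}\le r\quad\text{and}\quad\phi(p_j)-\phi(p_{j,\ell})\in M\ZZ_\ell^D\quad\text{for all primes $\ell$ dividing $M'$}.
\]

Consider the error $v'=v-\sum_j\phi(p_j)$. It has mass $0$, and its entries are at most $N'tr\le1/M$ in absolute value. It lies in $M\ZZ_\ell^D$ for every prime $\ell\ne5$, and its entries have $5$-adic valuation at least $-\max\{tL_1,v_5(M)\}$. Hence $v'\in5^{-L}M\ZZ^D$, and (M3) gives $v'=\sum_k\kappa s_k\delta_k$ with admissible $s_k$.

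In $Y_0$, replace one copy of $\omega_k(B(0))$ by $\omega_k(B(s_k))$ for each $k$, and adjoin $p_1,\dots,p_{N'}$. By~\eqref{eqn:absorb}, the sum of $\phi$ over the resulting multiset is
\[
2^e\beta+v'+\sum_j\phi(p_j)=N\sigma.
\]
So we have a multidesign of size $2^{c_0t}$, and Lemma~\ref{lem:distinct} gives (iii) for $d\ge3$.

Finally, the Hopf map $(z_1,z_2)\mapsto(2z_1\bar z_2,\abs{z_1}^2-\abs{z_2}^2)$ from $S^3$ to $S^2$ is given by integer quadratic forms and carries the uniform measure to the uniform measure. It sends a multidesign of strength $2t$ in $S^3$ to one of strength $t$ in~$S^2$. Another application of Lemma~\ref{lem:distinct} settles the case $d=2$.\hfill\qed

\begin{thebibliography}{99}

\bibitem{Arkhipov}
G.~I. Arkhipov, \emph{On the Hilbert--Kamke problem}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984), 3--52.

\bibitem{AK}
G.~I. Arkhipov and A.~A. Karatsuba, \emph{On local representation of zero by a form}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 948--961.

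\bibitem{BB}
Ei.~Bannai and Et.~Bannai, \emph{A survey on spherical designs and algebraic combinatorics on spheres}, European J. Combin. \textbf{30} (2009), 1392--1425.

\bibitem{BRV}
A.~Bondarenko, D.~Radchenko, and M.~Viazovska, \emph{Optimal asymptotic bounds for spherical designs}, Ann. of Math. (2) \textbf{178} (2013), 443--452.

\bibitem{CXX}
Z.~Cui, J.~Xia, and Z.~Xiang, \emph{Rational designs}, Adv. Math. \textbf{352} (2019), 541--571.

\bibitem{DGS}
P.~Delsarte, J.~M. Goethals, and J.~J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem{ER}
P.~Erd\H{o}s and R.~Rado, \emph{Intersection theorems for systems of sets}, J. London Math. Soc. \textbf{35} (1960), 85--90.

\bibitem{Hua}
L.-K. Hua, \emph{On Tarry's problem}, Quart. J. Math. \textbf{9} (1938), 315--320.

\bibitem{Kane}
D.~M. Kane, \emph{Small designs for path-connected spaces and path-connected homogeneous spaces}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6387--6414.

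\bibitem{KLP}
G.~Kuperberg, S.~Lovett, and R.~Peled, \emph{Probabilistic existence of regular combinatorial structures}, Geom. Funct. Anal. \textbf{27} (2017), 919--972.

\bibitem{MNW}
H.~N. Mhaskar, F.~J. Narcowich, and J.~D. Ward, \emph{Spherical Marcinkiewicz--Zygmund inequalities and positive quadrature}, Math. Comp. \textbf{70} (2001), 1113--1130.

\bibitem{Sardari}
N.~T. Sardari, \emph{Optimal strong approximation for quadratic forms}, Duke Math. J. \textbf{168} (2019), 1887--1927.

\bibitem{SW}
K.-U. Schmidt and C.~Wei\ss, \emph{Existence of small ordered orthogonal arrays}, arXiv preprint, 2021 (revised 2023).

\bibitem{SZ}
P.~D. Seymour and T.~Zaslavsky, \emph{Averaging sets: a generalization of mean values and spherical designs}, Adv. Math. \textbf{52} (1984), 213--240.

\bibitem{Xiang}
Z.~Xiang, \emph{Explicit spherical designs}, Algebr. Comb. \textbf{5} (2022), 347--369.

\bibitem{Zygmund}
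A.~Zygmund, \emph{Trigonometric series}, 2nd ed., Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
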